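\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tG}{\widetilde G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\LP}{{}^L\mathcal P}
\newcommand{\LbP}{{}^L\mathbf P}
\DeclareMathOperator{\Pic}{Pic}
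\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}

\title{Stacky dualities for Higgs bundles across the discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Away from the discriminant locus, Derryberry identified the shifted Cartier dual of the stack of Higgs bundles $\cM_\fg(C)/\Gamma$ with its Langlands dual $\cM_{^L\fg}(C)/\ann(\Gamma)$. We extend this duality over the entire Hitchin base, for every semisimple $\fg$, every $\Gamma$ and every curve of genus at least two. The regular loci of the two stacks are Cartier dual on the smooth site of the base. Moreover, after arbitrary base change, the regular locus of each classifies the translation invariant line bundles on the semistable Hitchin fibres of the other. In particular the Picard variety of every Hitchin fibre, including the nilpotent cone, is the Hitchin Prym of the Langlands dual group.
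\end{abstract}

\tableofcontents

\section{Introduction}

S-duality in four-dimensional gauge theory predicts that the Hitchin systems of Langlands dual groups are dual torus fibrations. For smooth fibres this was proved by Hausel and Thaddeus in type A \cite{HT} and by Donagi and Pantev in general \cite{DP}; see also \cite{CZ}. Motivated by the Coulomb branches of theories of class $\mathcal S$, Derryberry \cite{Der} found a form of the duality which allows all degrees and finite $B$-fields at once. He constructed a stack $\cM_\fg(C)$ of $\tG$-Higgs bundles ``of arbitrary degree'' and proved that
\begin{equation}\label{eq:der}
\left(\frac{\cM_\fg(C)}{\Gamma}\right)^D\cong\frac{\cM_{^L\fg}(C)}{\ann(\Gamma)}
\end{equation}
for every subgroup $\Gamma\subset H^1(C;Z(\tG))$. This holds over the complement of the discriminant $\Delta$ in the Hitchin base $A$. Whether it extends over $\Delta$ is left open in \cite[\S1.3.2]{Der}, and is the subject of this paper.

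Over $\Delta$ the stack $\cM=\cM_\fg(C)/\Gamma$ is no longer a group, although its open substack $\cP$ of everywhere regular Higgs bundles is. The left side of \eqref{eq:der} can therefore be read in two ways: as multiplicative line bundles on the group, or as translation invariant line bundles on the Hitchin fibre. We prove that both readings extend over all of $A$. Write $\LP$ for the regular locus of the right side of \eqref{eq:der}, and $\LbP$ for its coarse space. Theorem \ref{thm:A} states that
\begin{equation}\label{eq:A}
\Hom_S(\cP_S,B\Gm)\simeq\LP(S)\qquad\text{for every smooth }S\to A,
\end{equation}
and Theorem \ref{thm:B} states that for every degree $d$
\begin{equation}\label{eq:B}
\Pic^{\mathrm{inv}}(\cM^{d,ss}/A)\cong\LbP\qquad\text{as group spaces over }A.
\end{equation}
Smoothness of $S\to A$ cannot be dropped from \eqref{eq:A} (Example \ref{eg:nilp}). The isomorphism \eqref{eq:B} commutes with all base changes, so it applies to each fibre, however reducible or non-reduced.

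Most earlier work on singular fibres concerns type A. Autoduality of compactified Jacobians is due to Esteves, Gagn\'e and Kleiman for integral curves with double points \cite{EGK}, to Arinkin for integral planar curves \cite{Ari}, and to Melo, Rapagnetta and Viviani for fine compactified Jacobians of reduced planar curves \cite{MRV}. Derived equivalences in type A are proved in \cite{Ari,GS}, and beyond the elliptic locus by Toda \cite{Tod}. For general groups the closest result is that of Li \cite{Li}. For integral cameral curves, and Higgs fields valued in a line bundle of degree greater than $2g$, he constructs the Poincar\'e line bundle and shows that its Fourier--Mukai functor is fully faithful. Arinkin and Fedorov \cite{AF} study the relative Picard space of an integrable system with integral fibres.

Two ideas that we use come from elsewhere. That duality on the smooth site recovers N\'eron models goes back to Artin and Mazur \cite{MM}. N\'eron models were applied to autoduality by Kass \cite{Kas}, and to Lagrangian fibrations by Kim \cite{Kim}; see also \cite{dCKS}. We extend the Cartier duality of \cite{Der}, but we do not prove that its corollary, an equivalence of derived categories, extends over $\Delta$.

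\subsection{Summary of results}

Section \ref{s:review} reviews the duality \eqref{eq:der} and the facts we need about the Hitchin fibration.

Section \ref{s:main} contains the main results. In Sections \ref{ss:codim1}--\ref{ss:P} we describe the fibres over divisors in $A$, extend the Poincar\'e bundle, and prove \eqref{eq:A}. The passage to individual fibres requires a further argument, since a line bundle on a singular fibre need not deform. Section \ref{ss:inv} shows that a translation invariant one always does. A de Rham complex built from the Hamiltonian vector fields shows that its Chern class defines a nilpotent endomorphism of the homology of a nearby fibre. Monodromy and Hodge theory then force this endomorphism to vanish. Section \ref{ss:fibres} deduces \eqref{eq:B}.

Section \ref{s:eg} gives three examples. Appendix \ref{s:purity} proves a purity lemma for torsors under the regular centraliser, and Appendix \ref{s:special} treats $\mathfrak{sl}_2$ in genus two.

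\subsection{Notation and conventions}

We work over $\bC$. Fix a smooth connected projective curve $C$ of genus $g\geq2$, a point $x\in C$ with a local coordinate, and a square root of $K_C$. The semisimple Lie algebra $\fg$ has simply connected group $\tG$ and adjoint group $G_{\ad}$. Put $Z=Z(\tG)$ and $\pi=\pi_1(G_{\ad})$. Langlands duals are denoted by ${}^L(-)$, character groups by $(-)^\vee$, and shifted Cartier duals by $(-)^D=\mathcal Hom(-,B\Gm)$.

The Hitchin bases of $\fg$ and ${}^L\fg$ are identified as in \cite{DP} with a vector space $A$ of dimension $n=(g-1)\dim\fg$. Put $A^\circ=A\setminus\Delta$, and $S^\circ=S\times_AA^\circ$ for $S\to A$. The open set of generically regular semisimple characteristics is $A^\heartsuit$. An open subset is \emph{big} if its complement has codimension at least two.

The \emph{special case} is that in which $g=2$ and $\fg$ has a summand $\mathfrak{sl}_2$. For each such summand, the characteristics whose quadratic differential is the square of a one-form make up a divisor in $A$, which we call \emph{special}. The proofs in Sections \ref{ss:codim1}--\ref{ss:P} are written outside the special case, and Appendix \ref{s:special} supplies the changes. Only Lemma \ref{l:factorial} excludes that case from its statement.

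\section{Review of Higgs bundles and their duality}\label{s:review}

\subsection{Duality away from the discriminant}

Let $\fg$ be simple. Embed $Z$ in a torus $T$ as in \cite[\S3.2]{Der}, and let $\partial\colon\tG_\tau=(\tG\times T)/Z\to T/Z$ be the projection. Consider trace-free $\tG_\tau$-Higgs bundles $(E,\varphi)$ together with an isomorphism $\partial_*E\cong\cO(px)$, for some $p\in X_\bullet(T/Z)$. The stack $\cM_\fg(C)$ is the stack of these objects modulo twisting by $\cO(px)$, $p\in X_\bullet(T)$. For semisimple $\fg$ take the product over the simple summands.

The group $H^1(C;Z)$ of $Z$-torsors trivialised at $x$ acts on $\cM_\fg(C)$. Fix a subgroup $\Gamma$, with annihilator $\ann(\Gamma)\subset H^1(C;{}^LZ)$ for the cup product pairing, and put
\[
\cM=\cM_\fg(C)/\Gamma=\coprod_{d\in\pi}\cM^d,\qquad {}^L\cM=\cM_{^L\fg}(C)/\ann(\Gamma).
\]
Then $\cM$ is a $Z$-gerbe over a finite \'etale cover of the stack of $G_{\ad}$-Higgs bundles. All Hitchin maps will be denoted by $h$.

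The Hitchin section identifies everywhere regular Higgs bundles with torsors under the regular centraliser $J$ \cite[\S4.3]{Ngo}. Thus the regular locus $\cP\subset\cM$ is a commutative group stack, smooth over $A$, which acts on $\cM$. Let $H$ be the maximal torus. By \cite[Theorem 11.6]{DG}, $J$ is the sheaf of $W$-equivariant maps $f$ from the cameral cover to $H$ such that
\begin{equation}\label{eq:J}
\alpha(f)|_{D_\alpha}=1\quad\text{for every root }\alpha,
\end{equation}
where $D_\alpha$ is the fixed locus of the reflection $s_\alpha$.

The direct image of the structure sheaf of a cameral curve is a sum of $\cO_C$ and negative powers of $K_C$, so its global functions are constant. Each $D_\alpha$ is nonempty, as $\deg K_C>0$. By \eqref{eq:J}, regular Higgs bundles therefore have only central automorphisms. Hence $\cP$ is a $Z$-gerbe over a smooth group algebraic space $\bP\to A$, which is finite \'etale over the space $\bP_{\ad}$ of regular $G_{\ad}$-Higgs bundles. We define $\LP$ and $\LbP$ from ${}^L\cM$ in the same way.

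\begin{thm}[Derryberry {\cite[\S3.5]{Der}}]\label{thm:der}
Over $A^\circ$ we have $\cM=\cP$, and this stack is locally the product of an abelian scheme, $\pi$ and $BZ$. There is a biextension $\cL^\circ$ of $(\cP\times_A\LP)|_{A^\circ}$ by $\Gm$ which identifies each factor with the shifted Cartier dual of the other.\footnote{The construction in \cite{Der} is written for simple $\fg$. The case $\Gamma=H^1(C;Z)$ passes to products, and the deduction of the general case from it does not use simplicity.}
\end{thm}

In particular ${}^LZ=\pi^\vee$ and ${}^L\pi=Z^\vee$. By the local product decomposition, $\cL^\circ$ identifies $\LbP|_{A^\circ}$, for each $d$, with the part of the relative Picard space of $\cM^d|_{A^\circ}$ where the rational Chern class vanishes on the fibres.

\subsection{The Hitchin fibration}

We use the following known facts.
\begin{enumerate}
\item[(H1)] $\cM^d$ is an integral normal local complete intersection of dimension $2n$, faithfully flat over $A$. For connected reductive $G'$ the stack of $G'$-Higgs bundles has dimension $(2g-2)\dim G'+\dim Z(G')$ \cite[Theorems B, C]{dCFFM}.
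\item[(H2)] The semistable locus $\cM^{d,ss}$ has a normal good moduli space $\bM^d$, flat and projective over $A$ \cite[Theorem C]{dCFFM}. A power of $\det R\Gamma(C,\ad E)^{-1}$ descends to a relatively ample line bundle $\Theta$.
\item[(H3)] At points with finite automorphism group, for instance stable points, $\cM$ is smooth with a symplectic form $\sigma$. The Lie algebra of $\cP$ is the constant bundle $A^*$, and $v\in A^*$ acts by the Hamiltonian vector field of $v\circ h$ \cite[\S2]{BD}, \cite[\S4.13]{Ngo}.
\item[(H4)] $\bM^d$ is a symplectic variety. Hence it has rational singularities, and $\sigma^n$ trivialises its dualising sheaf \cite{Bea}.
\end{enumerate}
For (H4) see \cite{dCFFM}. Alternatively, it passes to products and finite quotients \cite{Bea}, so one may take $\fg$ simple and $\Gamma=0$. The special case is then covered by \cite{KY}. Otherwise the strictly semistable and orbifold loci come from proper reductive subgroups of maximal rank and have codimension at least four, so Flenner's extension theorem \cite{Fle} applies.

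From now on fix a degree $d$, and abbreviate $\cX=\cM^{d,ss}$ and $\bM=\bM^d$. The next lemma is a standard consequence of Koll\'ar's theorems.

\begin{lemma}\label{l:kollar}
The sheaf $R^ih_*\cO_\cX=R^ih_*\cO_\bM$ is locally free of rank $\binom ni$ and commutes with base change.
\end{lemma}
\begin{proof}
Apply \cite{Kol} to a resolution of $\bM$. By (H4), $Rh_*\cO_\bM$ is the sum of its shifted cohomology sheaves, and these are torsion-free. Duality gives $R\mathcal Hom(Rh_*\cO,\cO_A)\cong Rh_*\cO[n]$. So for $j>0$ the torsion sheaf $\mathcal Ext^j(R^ih_*\cO,\cO_A)$ is a summand of a torsion-free sheaf, and vanishes. This proves local freeness. Base change follows by flatness, and the rank is read off over $A^\circ$.
\end{proof}

The stack $\cX$ is flat over $A$ with proper good moduli space, so its stack of line bundles is algebraic and locally of finite type over $A$ \cite[Theorem 5.10]{AHR}. Since $h_*\cO_\cX=\cO_A$ universally, this stack is a $\Gm$-gerbe over an algebraic space $\Pic(\cX/A)$.

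\subsection{Framed Higgs bundles}

The fibre of $E$ at $x$ has a reduction to $\tG$, given by the trivialisation of $\partial_*E_x$. Its frames form a $\tG$-torsor $Y\to\cX$. An endomorphism of the semistable Higgs vector bundle $\ad E$ has constant rank, so framed objects have no automorphisms. Being cohomologically affine over $\bM$, the algebraic space $Y$ is then a scheme affine over $\bM$, with $\bM=Y/\!/\tG$. Analytic cohomology of $\cX=[Y/\tG]$ means cohomology of the simplicial analytic space $\tG^\bullet\times Y$.

\begin{lemma}\label{l:framed}
Let $a\in A$, and let $U$ range over balls centred at $a$.
\begin{enumerate}
\item The action of a basis of $A^*$ lifts to commuting $\tG$-invariant vector fields $v_1,\dots,v_n$ on $Y$ which annihilate $h^{-1}\cO_A$.
\item $H^i(\cX_a,\bZ)=\varinjlim H^i(\cX_U,\bZ)$.
\item Analytically $H^i(\cX_U,\cO)=H^0(U,R^ih_*\cO)$, and the algebraic and analytic groups $H^i(\cX_a,\cO)$ agree.
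\end{enumerate}
\end{lemma}
\begin{proof}
(1) The commutative group of $J$-torsors trivialised at $x$ acts on framed $G_{\ad}$-Higgs bundles, commuting with change of frame. Its Lie algebra surjects onto that of $\cP$. Lift the basis over the affine variety $A$, and pull the resulting vector fields back to the \'etale cover $Y$.

(2) Let $G_c\subset\tG$ be maximal compact. Over an affine open subset of $\bM$, there is a $G_c$-equivariant fibrewise deformation retraction of $Y$ onto its Kempf--Ness set, which is proper over that open subset \cite{Nee}. So the derived direct image of $\bZ$ along $\cX\to\bM$ commutes with base change. Now apply proper base change to $\bM\to A$.

(3) Over a Stein open subset of $\bM$ all terms of $\tG^\bullet\times Y$ are Stein. Averaging over $G_c$ contracts their complex of holomorphic functions onto the invariants, which are the holomorphic functions on the quotient. The same holds on the fibre over $a$. This reduces both claims to $\bM$, where they follow from GAGA and Cartan's Theorem B.
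\end{proof}

\section{Duality over the whole Hitchin base}\label{s:main}

\subsection{Hitchin fibres in codimension one}\label{ss:codim1}

Let $\fg$ be simple, and let $G'\subsetneq G_{\ad}$ be reductive of maximal rank, possibly disconnected. Put $\nu=\dim G_{\ad}-\dim G'$, and let $z$ be the dimension of the centre of $\operatorname{Lie}G'$. The roots of $\fg$ span the dual of the Cartan subalgebra, so $\nu\geq2z$. Also $\nu=2$ only if $\fg=\mathfrak{sl}_2$. Outside the special case it follows that
\begin{equation}\label{eq:count}
(g-1)\nu\geq4,\qquad (g-1)\nu-z\geq2.
\end{equation}

\begin{lemma}\label{l:factorial}
Outside the special case, every scheme smooth over $\cM$ is locally factorial.
\end{lemma}
\begin{proof}
A local complete intersection which is regular in codimension three is locally factorial \cite[XI 3.14]{SGA2}. So it suffices to show, for simple $\fg$, that $G_{\ad}$-Higgs bundles with infinite automorphism group occur in codimension at least four.

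Such a bundle is not stable, so its characteristic comes from the Hitchin base of a maximal Levi subgroup $G'$. The closure of the image of that base is irreducible, has codimension at least $(g-1)\nu-1\geq3$, and meets $A^\heartsuit$. Its part outside $A^\heartsuit$ thus has codimension at least four, and by flatness so has the preimage of this part.

Over $A^\heartsuit$ there are no nontrivial unipotent automorphisms. An infinite automorphism group therefore contains $\Gm$, and the Higgs bundle itself is induced from a maximal Levi subgroup. By (H1) these bundles have codimension at least $(2g-2)\nu-1\geq7$.
\end{proof}

\begin{prop}\label{p:codim1}
Let $a$ be a general point of a non-special prime divisor $D\subset A$.
\begin{enumerate}
\item Every $G_{\ad}$-Higgs bundle over $a$ is stable and has trivial automorphism group.
\item For every $d$ the fibre $\cM^d_a$ is integral, and $\cP^d_a$ is dense in it.
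\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $D\subset\Delta$, that $\fg$ is simple and that $\Gamma=0$.

(1) A non-stable Higgs bundle has the same characteristic as one induced from a proper Levi subgroup. So if (1) fails, some Higgs bundle over $a$ has a semisimple automorphism $s\neq1$. The conjugacy class of $s$ is constant along $C$, so this Higgs bundle reduces to the centraliser $G'$ of $s$. There are finitely many choices for $G'$ up to conjugacy, and for the induced $\pi_0(G')$-torsor on $C$.

Choose $\pi_0(G')$-stable spaces of homogeneous generators for the invariant polynomials of the identity component of $G'$. Then $a$ comes from $\bigoplus_jH^0(C;V_j\otimes K_C^j)$, where the $V_j$ are flat bundles with finite monodromy, $\rk V_1=z$, and $\sum(2j-1)\rk V_j=\dim G'$. By Riemann--Roch this space has dimension at most $(g-1)\dim G'+z$, which is at most $n-2$ by \eqref{eq:count}.

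(2) The stack $\cM^d$ is the cotangent cone of the stack $\mathcal B$ of $\tG_\tau$-bundles with fixed $\partial_*E$. Let $\cD$ be a component of $h^{-1}(D)$ in $\cM^d$. It is stable under scaling of the Higgs field, and Cartier by Lemma \ref{l:factorial}. Its ideal is an invertible graded module, so by graded Nakayama it is the pullback of a line bundle $N$ on $\mathcal B$. This pullback is trivial on smooth Hitchin fibres. But $\Pic\mathcal B\cong\bZ$ \cite[\S4.2]{BH} and $\Theta$ is ample on those fibres, so $N$ is trivial. Thus $\cD$ is the divisor of a function. This function comes from $A$, so $\cD=h^{-1}(D)$.

Next, $D$ meets $A^\heartsuit$. Otherwise, for every $y\in C$ it would be a component of the preimage of the discriminant under the surjective linear map of evaluation at $y$. It would then be invariant under translation by the kernels of all these maps, which span $A$.

For $a\in A^\heartsuit$ every $\cP^d_a$ is nonempty: modify the trivial $J_a$-torsor by a coweight at a point where $J_a$ is a torus. So $\cP^d|_D$ is dense in the irreducible stack $\cM^d|_D$. For $d=0$ its generic fibre is a connected smooth group, hence geometrically irreducible. For other $d$ it is a torsor under that group. Finally $\cM^d_a$ is Cohen--Macaulay and generically reduced, hence reduced.
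\end{proof}

Let $S\to A$ be smooth. In what follows, $R$ denotes the strict henselisation of $S$ at a point of codimension one lying over $\Delta$, and $Q$ is its fraction field. The closed point maps to the generic point of a divisor $D$, whose equation is a uniformiser of $R$. Statements over $R$ abbreviate statements over a sufficiently small \'etale neighbourhood. Put $\theta=c_1(\Theta)$, and view it as a symplectic form on $H_1(\bM_t,\bQ)$ for $t\in A^\circ$.

\begin{cor}\label{c:neron}
\begin{enumerate}
\item If $D$ is not special, then $\bP(R)=\bP(Q)$.
\item Let $\gamma$ be the monodromy on $H_1(\bM_t,\bQ)$ around a general point of any divisor $D\subset\Delta$. Then $\im(\gamma-1)$ is zero, a line, or a plane on which $\theta$ is nondegenerate.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Near the generic point of $D$, the $G_{\ad}$-Higgs bundles form a smooth variety, proper over the base. A $Q$-point of $\bP_{\ad}$ extends uniquely to an $R$-point of this variety. Since $S\to A$ is smooth, $dh$ is surjective along the extension. By (H3) the orbit of its closed point has dimension $n$. This orbit meets the dense regular locus of the fibre, so the point is regular. Hence $\bP_{\ad}(R)=\bP_{\ad}(Q)$, and the same follows for the finite \'etale cover $\bP$.

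(2) By (1), the degree zero part of $\bP_R$ is the N\'eron model of its generic fibre \cite[7.1]{BLR}. Let $\mu$ and $\lambda$ be the toric and unipotent ranks of its special fibre. For general $a\in D$, the connected affine part of $\bP_a$ has a fixed point on the projective Hitchin fibre. By (H3), $dh$ has rank at most $n-\mu-\lambda$ there. These points dominate $D$, so generic smoothness gives $\mu+\lambda\leq1$. Now $\im(\gamma-1)$ is the orthogonal complement of the invariants of $\gamma$. By \cite[IX, \S2]{SGA7} it has dimension $\mu+2\lambda$, and the radical of $\theta$ on it has dimension $\mu$.
\end{proof}

\subsection{Extending the Poincar\'e bundle}

\begin{prop}\label{p:poincare}
The line bundle $\cL^\circ$ extends to a line bundle $\cL$ on $\cM\times_A\LP$. After rescaling by units on $A^\circ$ which depend only on the degrees, its two multiplication laws extend to isomorphisms
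\begin{equation}\label{eq:laws}
\cL_{p\cdot m,\xi}\cong\cL_{p,\xi}\otimes\cL_{m,\xi},\qquad \cL_{m,\xi+\xi'}\cong\cL_{m,\xi}\otimes\cL_{m,\xi'},
\end{equation}
for $p\in\cP$, $m\in\cM$ and $\xi,\xi'\in\LP$. These make $\cL|_{\cP\times_A\LP}$ a biextension, for which Theorem \ref{thm:der} still holds.
\end{prop}
\begin{proof}
The stack $\cM\times_A\LP$ is smooth over $\cM$, so an extension exists by Lemma \ref{l:factorial}. Let $\Phi$ be the group of Laurent monomials in fixed equations of the prime divisors contained in $\Delta$. On each component of $\cP\times_A\cP\times_A\LP$ the first law is a rational isomorphism of line bundles, with divisor supported over $\Delta$. By Proposition \ref{p:codim1}, this is the divisor of a unique element of $\Phi$. Divide by that element, and do the same for the second law.

Each biextension axiom now holds up to an element of $\Phi$ with trivial divisor, so it holds exactly. Over $A^\circ$ we have changed $\cL^\circ$ by a biextension of $\pi\times{}^L\pi$. This changes neither the induced maps on sheaves of isomorphism classes nor those on automorphisms. Finally, $\cP$ is big in the normal stack $\cM$ by Proposition \ref{p:codim1}, so the laws extend to all $m\in\cM$.
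\end{proof}

\subsection{Dualising $\cP$}\label{ss:P}

Consider two \'etale sheaves on the category of smooth $A$-schemes:
\begin{itemize}
\item $\cF_1$ is the sheaf of isomorphism classes of $\cP^D$;
\item $\cF_2$ is the sheaf of those sections of $\Pic(\cX/A)$ whose rational Chern class vanishes on the fibres over $A^\circ$.
\end{itemize}
The bundle $\cL$ defines homomorphisms $\rho\colon\LbP\to\cF_i$, which are isomorphisms over $A^\circ$.

\begin{prop}\label{p:smooth}
Both homomorphisms $\rho$ are isomorphisms of sheaves on smooth $A$-schemes.
\end{prop}
\begin{proof}
Let $S\to A$ be smooth. Locally a section $\chi$ of $\cF_i$ has an underlying line bundle on $\cP_S$, respectively $\cX_S$. We first claim that $\chi=0$ if this bundle is, in each degree, pulled back from $S$. For $\cF_2$ this is the definition. For $\cF_1$, note that a unit on $\cP_S^{e}\times_S\cP_S^{e'}$ is constant on the fibres over $S^\circ$. It comes from a unit on $S$, because the image of this stack in $S$ is big. So $\chi$ comes from a commutative extension of $\pi$ by $\Gm$, and these split \'etale locally.

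It follows that a section which vanishes on a big open subset of $S$ is zero. Indeed, its line bundles are pulled back from that subset, and by normality they are pulled back from $S$.

Next consider the stalk at $R$. If $\chi\in\cF_i(R)$ vanishes over $Q$, then in each degree its line bundle is given by a divisor supported on the special fibre. That fibre is integral by Proposition \ref{p:codim1}, so the divisor is principal and $\chi=0$. Thus $\cF_i(R)\to\cF_i(Q)$ is injective. By Corollary \ref{c:neron}, $\LbP(R)=\LbP(Q)=\cF_i(Q)$. Hence $\rho$ is bijective on the stalks at all points of $S$ of codimension at most one.

A section of $\ker\rho$ therefore vanishes on a big open subset, and so vanishes by Lemma \ref{l:purity}. Given $\chi\in\cF_i(S)$, its local preimages glue over a big open subset. By Lemma \ref{l:purity} they extend to $\xi\in\LbP(S)$. Then $\chi-\rho(\xi)$ vanishes on a big open subset, so it is zero.
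\end{proof}

\begin{thm}\label{thm:A}
Let $g\geq2$, let $\fg$ be semisimple, and let $\Gamma\subset H^1(C;Z)$ be any subgroup. For every smooth morphism $S\to A$, the biextension $\cL$ induces equivalences of Picard groupoids
\[
\LP(S)\simeq\Hom_S(\cP_S,B\Gm),\qquad \cP(S)\simeq\Hom_S(\LP_S,B\Gm).
\]
\end{thm}
\begin{proof}
By symmetry we treat the first functor. It is an isomorphism on sheaves of isomorphism classes by Proposition \ref{p:smooth}. On automorphisms it is the first map in
\[
{}^LZ(S)\to\Hom(\cP_S,\Gm)\hookrightarrow\Hom(\cP_{S^\circ},\Gm)={}^LZ(S^\circ).
\]
The composite is bijective, hence so is the first map.
\end{proof}

\subsection{Invariant line bundles on a singular fibre}\label{ss:inv}

An element $v\in A^*=\operatorname{Lie}\cP_a$ defines a translation $t_v$ of $\cX_a\times\operatorname{Spec}\bC[\epsilon]$. For a line bundle $L$ on $\cX_a$, let $\delta_L(v)\in H^1(\cX_a,\cO)$ be the class of $t_v^*L\otimes L^{-1}$.

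\begin{defn}\label{d:inv}
The line bundle $L$ is \emph{translation invariant} if $\delta_L=0$.
\end{defn}

On an abelian variety this is the usual characterisation of $\Pic^0$.

\begin{prop}\label{p:key}
Let $a\in A$ be any point and let $L$ be a translation invariant line bundle on $\cX_a$. Suppose that $c\in H^2(\cX_U,\bZ)$ restricts to $c_1(L)$, where $U$ is a ball about $a$. Then $c$ vanishes in $H^2(\cX_t,\bQ)=H^2(\bM_t,\bQ)$ for all $t\in U^\circ$.
\end{prop}
\begin{proof}
Since $U^\circ$ is connected we may shrink $U$, and it suffices to treat one $t$. Assume that $H^*(\bM_U,\bQ)=H^*(\bM_a,\bQ)$. Define an endomorphism $u$ of $H_1(\bM_t,\bQ)$ by $c(-,-)=\theta(u-,-)$.

\emph{Step 1: computing intersection numbers on the singular fibre.} Using Lemma \ref{l:framed}(1), form the sheaf of differential graded algebras
\[
\cK=\cO\otimes\textstyle\bigwedge^\bullet(e_1,\dots,e_n),\qquad df=\sum v_i(f)e_i,\quad de_i=0,
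\]
on $\tG^\bullet\times Y$. Its differential is $\cO_A$-linear, so it restricts to every fibre. It receives a map from the constant sheaf $\bC$. On $\cX_t$ it computes the de Rham cohomology of $\bM_t$, because the $v_i$ frame the tangent bundle there.

The $v_i$ act by zero on $R^nh_*\cO$, since they do so over $A^\circ$ and this sheaf is locally free. By Lemmas \ref{l:kollar} and \ref{l:framed}(3),
\[
\mathbb H^{2n}(\cX_U,\cK)=H^0(U,R^nh_*\cO),\qquad \mathbb H^{2n}(\cX_a,\cK)=H^n(\cX_a,\cO),
\]
and restriction is evaluation at $a$. Trivialise $\omega_{\bM/A}$ using $\sigma^n$ and a constant volume form on $A$. By (H3), on smooth fibres this trivialisation is a fixed multiple of $e_1\wedge\dots\wedge e_n$. After scaling, the trace $R^nh_*\omega_{\bM/A}\to\cO_A$ therefore sends a class $\eta\in H^{2n}(\cX_U,\bC)$ to a holomorphic function on $U$ whose value at $s\in U^\circ$ is $\int_{\bM_s}\eta$. This function is constant. Evaluating at $a$, we find that
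\begin{equation}\label{eq:trace}
\eta\mapsto0\text{ in }\mathbb H^{2n}(\cX_a,\cK)\quad\Longrightarrow\quad\int_{\bM_t}\eta=0.
\end{equation}

\emph{Step 2: $u$ is nilpotent.} As in de Rham cohomology, $d\log$ lifts the Chern class of a line bundle $N$ on $\cX_a$ to $\mathbb H^2(\cX_a,\cK^{\geq1})$. Up to a nonzero constant, the image of this lift in $H^1(\cX_a,\cK^1)$ is $\sum\delta_N(v_i)e_i$. Since $\delta_L=0$, the class $c$ lifts on $\cX_a$ to $\cK^{\geq2}$. For $k\geq1$ the product $c^k\theta^{n-k}$ then lifts to $\cK^{\geq n+k}=0$. By \eqref{eq:trace}, $\int_{\bM_t}c^k\theta^{n-k}=0$. So the Pfaffian of $y\theta-c$, as a polynomial in $y$, is a multiple of $y^n$, and $u$ is nilpotent.

On the other hand $\int_{\bM_t}\theta^n\neq0$, so \eqref{eq:trace} gives $\delta_\Theta(v_1)\cdots\delta_\Theta(v_n)\neq0$ in $H^n(\cX_a,\cO)$. The space $H^1(\cX_a,\cO)$ has dimension $n$, and every nonzero ideal of an exterior algebra contains its top degree. Hence
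\begin{equation}\label{eq:wedge}
\textstyle\bigwedge^2H^1(\bM_a,\cO)\to H^2(\bM_a,\cO)\quad\text{is injective.}
\end{equation}

\emph{Step 3: $c$ comes from $H^1(\bM_a)$.} The group $\pi_1(U^\circ,t)$ is generated by loops around general points of the divisors in $\Delta\cap U$. If $\gamma$ is the monodromy of such a loop, then $u$ commutes with $\gamma$ and preserves $\im(\gamma-1)$. Two alternating forms on a plane are proportional, so by Corollary \ref{c:neron}(2) $u$ acts on $\im(\gamma-1)$ by a scalar. This scalar is zero by Step 2.

Thus $c$ descends to the coinvariants of $H_1(\bM_t,\bQ)$. In other words $c|_{\bM_t}\in\bigwedge^2I$, where $I\subset H^1(\bM_t,\bQ)$ is the space of $\pi_1(U^\circ,t)$-invariants. Let $\widetilde\bM\to\bM$ be a projective resolution which is an isomorphism over $A^\circ$. For small $U$, the local invariant cycle theorem \cite[6.2.9]{BBD} says that $H^1(\widetilde\bM_U,\bQ)\to I$ is surjective. As $\bM$ has rational singularities, the exponential sequence gives $H^1(\widetilde\bM_U,\bQ)=H^1(\bM_U,\bQ)$. So there is a class
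\[
c'\in\textstyle\bigwedge^2H^1(\bM_U,\bQ)=\bigwedge^2H^1(\bM_a,\bQ)
\]
which agrees with $c$ on $\bM_t$, and hence on all fibres over $U^\circ$. The classes $c$ and $c'$ then define the same section of the vector bundle $R^2h_*\cO$. This section vanishes at $a$, where $c$ is a Chern class. By \eqref{eq:wedge}, $c'$ maps to zero in $\bigwedge^2H^1(\bM_a,\cO)$.

\emph{Step 4: positivity.} Let $H^{1,0}$ be the kernel of $H^1(\bM_a,\bC)\to H^1(\bM_a,\cO)$, and let $X_1,\dots,X_r$ be resolutions of the reduced components of $\bM_a$. The projection of $H^1(\bM_a,\bC)$ to the Hodge quotient $\operatorname{gr}_F^0$ factors through $H^1(\bM_a,\cO)$. So $H^{1,0}$ lies in $F^1$ and meets the weight zero part trivially. Pullback therefore embeds $H^{1,0}$ in $\bigoplus_j H^0(X_j,\Omega^1)$. In particular $H^{1,0}\cap\overline{H^{1,0}}=0$. By Step 3 the real class $c'$ lies in $H^{1,0}\wedge H^1(\bM_a,\bC)$, and so also in the conjugate space. The intersection of these two spaces is $H^{1,0}\wedge\overline{H^{1,0}}$.

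By flatness, the cycle $[\bM_t]$ is homologous in $\bM_U$ to $\sum m_j[X_j]$ with all $m_j>0$. Hence for $\alpha,\beta\in H^{1,0}$ with $\alpha\neq0$,
\[
\int_{\bM_t}\alpha\,\beta\,\theta^{n-1}=0,\qquad i\int_{\bM_t}\alpha\,\bar\alpha\,\theta^{n-1}>0.
\]
Choose a basis $\alpha_k$ of $H^{1,0}$, orthonormal for this Hermitian form, in which $c'=i\sum\lambda_k\,\alpha_k\wedge\bar\alpha_k$. The pairing $\int_{\bM_t}\alpha\beta\theta^{n-1}$ on $H^1(\bM_t,\bC)$ is a nonzero multiple of the form dual to $\theta$. So, up to scale, the $\alpha_k$ and $\bar\alpha_k$ restrict to part of a symplectic basis, and each $\lambda_k$ is a nonzero multiple of an eigenvalue of $u$. By Step 2 all the $\lambda_k$ vanish. Thus $c'=0$.
\end{proof}

\begin{cor}\label{c:smooth}
The space $\Pic(\cX/A)$ is smooth over $A$ at every translation invariant line bundle $L$.
\end{cor}
\begin{proof}
By Lemma \ref{l:framed}(2), $c_1(L)$ extends to a class $c\in H^2(\cX_U,\bZ)$. Its image in $H^2(\cX_U,\cO)$ is a section of a vector bundle on $U$. By Proposition \ref{p:key} it vanishes on $U^\circ$, so it is zero. Hence $c$ is the Chern class of an analytic line bundle on $\cX_U$. Since $H^1(\cX_U,\cO)\to H^1(\cX_a,\cO)$ is surjective, we can choose this bundle to restrict to $L$.

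Let $(B,\mathfrak m)$ be a local Artin $\bC$-algebra with residue field $\bC$, with a map $\operatorname{Spec}B\to A$ centred at $a$. The exponential identifies $1+\mathfrak m\cO_{\cX_B}$ with $\mathfrak m\cO_{\cX_B}$. The cohomology of this sheaf is $R^ih_*\cO\otimes\mathfrak m$, both algebraically and analytically. The obstruction to extending $L$ over $B$ vanishes analytically, hence algebraically. The extensions form a torsor under $R^1h_*\cO\otimes\mathfrak m$, so they lift along every surjection of such algebras.
\end{proof}

\subsection{Dualising the Hitchin fibres}\label{ss:fibres}

\begin{thm}\label{thm:B}
Let $g\geq2$, let $\fg$ be semisimple, let $\Gamma\subset H^1(C;Z)$ be any subgroup, and let $d\in\pi$. The translation invariant line bundles are the $\bC$-points of an open subgroup $\Pic^{\mathrm{inv}}(\cM^{d,ss}/A)$ of the relative Picard space. The Poincar\'e bundle induces an isomorphism of group algebraic spaces over the whole Hitchin base,
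\[
\rho\colon\LbP\xrightarrow{\ \sim\ }\Pic^{\mathrm{inv}}(\cM^{d,ss}/A),\qquad \xi\mapsto\cL_\xi.
\]
If $\xi$ has degree $e$, then $Z$ acts on $\cL_\xi$ by the character $e\in Z^\vee$, and ${}^LZ=\operatorname{Aut}(\xi)$ acts by the character $d\in({}^LZ)^\vee$.
\end{thm}
\begin{proof}
Each $\cL_\xi$ is translation invariant by \eqref{eq:laws}. Conversely, let $L$ be translation invariant on $\cX_a$. By Corollary \ref{c:smooth}, its class has a connected \'etale neighbourhood $S\to\Pic(\cX/A)$ which is smooth over $A$. We may assume that this map is given by a line bundle on $\cX_S$.

Choose an analytic local section of $S\to A$ through the given point. Proposition \ref{p:key}, applied to the Chern class along this section, shows that the fibrewise rational Chern class vanishes at some point of $S^\circ$. As $S^\circ$ is connected, it vanishes at all of them. So our map is a section of $\cF_2$, and by Proposition \ref{p:smooth} it factors through $\rho$. In particular all points of $S$ are translation invariant.

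The translation invariant locus $\Pic^{\mathrm{inv}}$ is therefore open and smooth over $A$, and its inclusion is a section of $\cF_2$. Proposition \ref{p:smooth} gives a morphism $\psi\colon\Pic^{\mathrm{inv}}\to\LbP$ with $\rho\psi=\mathrm{id}$. Then $\rho\psi\rho=\rho$. Since $\LbP$ is smooth over $A$, the injectivity in the same proposition gives $\psi\rho=\mathrm{id}$. Finally, the two characters are locally constant, and they are as stated over $A^\circ$.
\end{proof}

\begin{cor}\label{c:pic0}
For every $a\in A$ and $d\in\pi$, the Picard variety $\Pic^0(\bM^d_a)$ of the projective scheme $\bM^d_a$ is the identity component of $\LbP_a$.
\end{cor}
\begin{proof}
Pullback $\Pic(\bM_a)\to\Pic(\cX_a)$ is injective, because $\bM_a$ is the good moduli space of $\cX_a$. It is bijective on Lie algebras by Lemma \ref{l:kollar}. So it identifies the identity components.
\end{proof}

Taking $\Gamma$ Lagrangian extends the self-duality of the stacks proposed in \cite{Der} as Coulomb branches.

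\begin{cor}
Let $\fg$ be simply laced and $\Gamma=\ann(\Gamma)$. Then $\cP^D\simeq\cP$ on the smooth site of $A$, and $\Pic^{\mathrm{inv}}(\cM^{d,ss}/A)\cong\bP$ over $A$ for every $d$.
\end{cor}

\section{Examples of dual fibres}\label{s:eg}

\begin{eg}[Langlands dual groups]
Let $G=\tG/Z'$ and $\Gamma=H^1(C;Z')$. For $d\in\pi_1(G)$, the space $\bM^d$ is the moduli space of semistable $G$-Higgs bundles of degree $d$, and $\ann(\Gamma)$ corresponds in the same way to ${}^LG$. Corollary \ref{c:pic0} becomes
\[
\Pic^0\big(\mathbf{Higgs}^d_G(C)_a\big)\cong H^1(C;J_a^{\,{}^LG})_0\qquad\text{for all }a\in A.
\]
For $a\notin\Delta$ this is the duality of Hitchin Pryms in \cite{DP}.
\end{eg}

\begin{eg}[$B$-fields]
A character $e$ of $Z$ turns the gerbe of liftings into a $\Gm$-gerbe, whose trivialisations are the line bundles of weight $e$. By Theorem \ref{thm:B}, the regular dual Higgs bundles of degree $e$ over any $a$ classify the translation invariant trivialisations of this gerbe on the fibre of degree $d$. This is the form of SYZ duality used in \cite{HT}.
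\end{eg}

\begin{eg}[The nilpotent cone]\label{eg:nilp}
At $a=0$ the regular centraliser of an adjoint group is a vector group, so the fibre of $\bP_{\ad}$ is $\bC^n$. The same holds for the dual group. Its finite \'etale cover $\LbP_0$ splits, with kernel $H^1(C;{}^LZ)/\ann(\Gamma)=\Gamma^\vee$. In every degree, the semistable nilpotent cone therefore has
\[
\Pic^{\mathrm{inv}}(\cM^{d,ss}_0)\cong\bC^n\times\Gamma^\vee.
\]
Likewise $\cP_0$ is built from $\bC^n$, a finite group and $BZ$. As $\operatorname{Ext}^1_\bC(\mathbb G_a,\Gm)=0$, it carries only finitely many multiplicative line bundles up to isomorphism. So $\cP_0^D\not\simeq\LP_0$, and Theorem \ref{thm:A} is false for arbitrary $S$.
\end{eg}

\appendix

\section{Purity for torsors under the regular centraliser}\label{s:purity}

\begin{lemma}\label{l:purity}
If $S\to A$ is smooth and $S'\subset S$ is big, then $\bP(S)=\bP(S')$.
\end{lemma}
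\begin{proof}
Since $\bP\to\bP_{\ad}$ is finite \'etale, it suffices to show that a $J$-torsor $\mathcal T$ for $G_{\ad}$ on $X'=C\times S'$ extends uniquely to $X=C\times S$. As $J$ is affine over $X$, its sections extend uniquely across codimension two. So we need only show that $\mathcal T$ becomes trivial when $X$ is replaced by its henselisation at a closed point.

Evaluation of characteristics is a smooth map from $C\times A$ to the twisted adjoint quotient. Hence the cameral cover $\widetilde X$ and its divisors $D_\alpha$ are regular. Replace $\widetilde X$ by one of its local components, with closed point $y$, and $W$ by the stabiliser of $y$. This is the Weyl group of the roots $\alpha$ with $y\in D_\alpha$, and \eqref{eq:J} holds with these roots.

The torsor $\mathcal T$ induces an $H$-torsor on the preimage $\widetilde X'$ of $X'$. It has a section $s$, since $\widetilde X$ is regular and local. Locally on $X'$ write $s=s_0f$, with $s_0$ a section of $\mathcal T$ and $f$ a map to $H$. Then
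\[
b_w={}^wf/f,\qquad c_\alpha=\alpha(f)|_{D_\alpha}
\]
are independent of $s_0$, and $b_{s_\alpha}|_{D_\alpha}=\alpha^\vee(c_\alpha)^{-1}$. The cocycle $b$ extends to $\widetilde X$. So $c_\alpha^2=\alpha(b_{s_\alpha})^{-1}$ extends to a unit on $D_\alpha$, and by normality so does $c_\alpha$.

The simple roots are linearly independent. After multiplying $s$ by a constant, we may thus assume that $c_\alpha(y)=1$ for all simple $\alpha$. Then $b_w(y)=1$ for simple reflections $w$, and hence for all $w$. The kernel of $H(\widetilde X)\to H(y)$ is uniquely divisible, so its first $W$-cohomology vanishes. Multiplying $s$ by an element of this kernel, we obtain $b=1$.

Now $c_\alpha^2=1$, so $c_\alpha=1$ for simple $\alpha$. The maps $f$ are $W$-equivariant, so $c_\alpha=1$ for all $\alpha$. By \eqref{eq:J} the maps $f$ are sections of $J$, and $s$ is a section of $\mathcal T$.
\end{proof}

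\section{Summands $\mathfrak{sl}_2$ in genus two}\label{s:special}

Let $g=2$. For a summand $\mathfrak{sl}_2$, let $\varpi\colon\Sigma\to C\times A$ be the spectral curve $y^2=q$, whose total space is smooth. Higgs bundles are written as $E=\varpi_*N\otimes K_C^{1/2}$, and they are regular when $N$ is invertible. Over a general point of the special divisor, $\Sigma$ consists of two copies $\Sigma_1,\Sigma_2$ of $C$ meeting in two nodes. Invertible sheaves are dense in the fibre of each $\cM^d$ there, and the components $\cD_k$ of that fibre are indexed by $k=\deg N|_{\Sigma_1}\in\bZ$. The action of $\Gamma$ preserves $k$. Four arguments need to be supplemented.

\paragraph{Proposition \ref{p:codim1}.} Only $\fg=\mathfrak{sl}_2$ remains. The differentials all of whose zeros have even order form the special divisor together with a set of dimension one. So at a general point of any other divisor, $q$ has a zero of odd order. The spectral curve is then integral, and no Higgs bundle reduces to the normaliser of the torus. This gives (1). The normalised spectral curve is ramified over $C$, so the Prym is connected \cite{HP}. Invertible sheaves are dense in the compactified Jacobian of a planar integral curve. They are therefore dense in each fibre of the determinant, these fibres being translates of each other. This gives (2).

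\paragraph{Corollary \ref{c:neron}(2).} Along a special divisor the two vanishing cycles on the spectral curve are homologous up to sign. By the Picard--Lefschetz formula, $\gamma-1$ has rank at most one.

\paragraph{Proposition \ref{p:poincare}.} The bundle $\cL^\circ$ is obtained in \cite[\S\S3.4--3.5]{Der} by restriction and descent from the Poincar\'e bundles of the groups $\tG_\tau$. So its pullback to $\cM_\fg(C)\times_A\cM_{^L\fg}(C)$ is an external product over the simple summands. For $\mathfrak{sl}_2$, where $\tG_\tau=GL_2$, it is up to inversion the Deligne pairing on $\Sigma$,
\[
\langle N,N'\rangle=\det R\Gamma(N\otimes N')\otimes\det R\Gamma(N)^{-1}\otimes\det R\Gamma(N')^{-1}\otimes\det R\Gamma(\cO_\Sigma).
\]
This is defined over all of $A$ whenever $N'$ is invertible. Extend the other factors by Lemma \ref{l:factorial}.

The finite group $\Gamma\times\ann(\Gamma)$ fixes every prime divisor over $\Delta$. So the divisors of the descent isomorphisms define a homomorphism from it to a torsion-free group. They therefore vanish, and the extension descends to a line bundle $\cL$. The Deligne pairing is bimultiplicative over all of $A$, and any two multiplication laws over $A^\circ$ differ on each component by a unit on $A^\circ$. So the laws of $\cL^\circ$ again have divisors pulled back from $A$, and the rest of the proof applies.

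\paragraph{Proposition \ref{p:smooth}.} We must show that $\rho$ is bijective on the stalk at $R$ when $D$ is special.

First, $\LbP(R)\to\LbP(Q)$ is surjective, with kernel generated by the class of $\cO(\Sigma_1)$. It suffices to check this for $PGL_2$, since the other summands have good reduction and $\LbP\to\LbP_{\ad}$ is finite \'etale. Here $J=\varpi_*\Gm/\Gm$. The obstruction to lifting a $J$-torsor on $C_Q$ to a line bundle on $\Sigma_Q$ is a Brauer class which dies on $\Sigma_Q$. Its residue along the special fibre vanishes, since $\varpi$ is generically \'etale along $\Sigma_1$ with trivial residue extension. So it lies in $\operatorname{Br}(C_R)=0$. The resulting line bundle extends over the regular surface $\Sigma_R$, uniquely up to a power of $\cO(\Sigma_1)$. As $J$-torsors on $C_R$ also lift, this proves the claim.

By the formula for the Deligne pairing with a vertical divisor, $\rho$ sends $\cO(\Sigma_1)$ to $\cO(\pm\sum k\cD_k)$. It remains to show that this class freely generates the kernel of $\cF_i(R)\to\cF_i(Q)$. An element of that kernel is given in each degree by a Cartier divisor $\sum f(k)\cD_k$, with $f$ unique up to a constant. For $\cF_1$, multiplicativity forces $f$ to be affine linear, with the same slope in all degrees, as required.

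For $\cF_2$, let $E$ have degree $\varepsilon\in\{0,1\}$. When $N$ is invertible, the invariant line subbundles of $E$ have degrees $k-1$ and $\varepsilon-k-1$. So the semistable fibre has components $\cD_0,\cD_1$ if $\varepsilon=1$, and $\cD_{-1},\cD_0,\cD_1$ if $\varepsilon=0$. In the first case every $f$ is affine linear.

In the second case, subtracting an affine linear function leaves a Cartier divisor $m\cD_1$. The components $\cD_{\pm1}$ consist of the bundles having an invariant line subbundle of degree zero, for one or the other eigenvalue. They meet exactly in the direct sums. In the $\mathfrak{sl}_2$ factor these form a nonempty stack of dimension one, inside a fibre of dimension three. So $\cD_1\cap\cD_{-1}$ has codimension two in $\cD_{-1}$, and $m\cD_1$ can be Cartier only if $m=0$. This completes the proof. \qed

\begin{thebibliography}{99}\small
\bibitem{AHR} J. Alper, J. Hall, D. Rydh, A Luna \'etale slice theorem for algebraic stacks, Ann. of Math. 191 (2020).
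\bibitem{Ari} D. Arinkin, Autoduality of compactified Jacobians for curves with plane singularities, J. Algebraic Geom. 22 (2013).
\bibitem{AF} D. Arinkin, R. Fedorov, Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration, Duke Math. J. 165 (2016).
\bibitem{Bea} A. Beauville, Symplectic singularities, Invent. Math. 139 (2000).
\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers, Ast\'erisque 100 (1982).
\bibitem{BD} A. Beilinson, V. Drinfeld, Quantization of Hitchin's integrable system and Hecke eigensheaves, preprint.
\bibitem{BH} I. Biswas, N. Hoffmann, The line bundles on moduli stacks of principal bundles on a curve, Doc. Math. 15 (2010).
\bibitem{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, N\'eron Models, Springer, 1990.
\bibitem{CZ} T.-H. Chen, X. Zhu, Geometric Langlands in prime characteristic, Compos. Math. 153 (2017).
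\bibitem{dCFFM} M. de Cataldo, R. Fringuelli, A. Fernandez Herrero, M. Mauri, Hitchin fibrations are Ng\^o fibrations, arXiv:2502.04966.
\bibitem{dCKS} M. de Cataldo, Y.-J. Kim, C. Schnell, Meromorphic group actions and the support theorem for Lagrangian fibrations, arXiv:2607.12312.
\bibitem{Der} R. Derryberry, Stacky dualities for the moduli of Higgs bundles, Adv. Math. 368 (2020), arXiv:1810.00928.
\bibitem{DG} R. Donagi, D. Gaitsgory, The gerbe of Higgs bundles, Transform. Groups 7 (2002).
\bibitem{DP} R. Donagi, T. Pantev, Langlands duality for Hitchin systems, Invent. Math. 189 (2012).
\bibitem{EGK} E. Esteves, M. Gagn\'e, S. Kleiman, Autoduality of the compactified Jacobian, J. London Math. Soc. 65 (2002).
\bibitem{Fle} H. Flenner, Extendability of differential forms on non-isolated singularities, Invent. Math. 94 (1988).
\bibitem{GS} M. Groechenig, S. Shen, Complex K-theory of moduli spaces of Higgs bundles, arXiv:2212.10695.
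\bibitem{SGA2} A. Grothendieck, Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2), North-Holland, 1968.
\bibitem{SGA7} A. Grothendieck, Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I), Lecture Notes in Math. 288, 1972.
\bibitem{HP} T. Hausel, C. Pauly, Prym varieties of spectral covers, Geom. Topol. 16 (2012).
\bibitem{HT} T. Hausel, M. Thaddeus, Mirror symmetry, Langlands duality, and the Hitchin system, Invent. Math. 153 (2003).
\bibitem{Kas} J. L. Kass, Autoduality holds for a degenerating abelian variety, arXiv:1507.07963.
\bibitem{KY} Y.-H. Kiem, S.-B. Yoo, The stringy E-function of the moduli space of Higgs bundles with trivial determinant, Math. Nachr. 281 (2008).
\bibitem{Kim} Y.-J. Kim, The N\'eron model of a higher-dimensional Lagrangian fibration, arXiv:2410.21193.
\bibitem{Kol} J. Koll\'ar, Higher direct images of dualizing sheaves I, II, Ann. of Math. 123, 124 (1986).
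\bibitem{Li} M. Li, The Poincar\'e line bundle and autoduality of Hitchin fibers, arXiv:2005.01396.
\bibitem{MM} B. Mazur, W. Messing, Universal Extensions and One Dimensional Crystalline Cohomology, Lecture Notes in Math. 370, 1974.
\bibitem{MRV} M. Melo, A. Rapagnetta, F. Viviani, Fourier--Mukai and autoduality for compactified Jacobians I, II, arXiv:1207.7233, arXiv:1308.0564.
\bibitem{Nee} A. Neeman, The topology of quotient varieties, Ann. of Math. 122 (1985).
\bibitem{Ngo} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, Publ. Math. IH\'ES 111 (2010).
\bibitem{Tod} Y. Toda, The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus, arXiv:2606.28878.
\end{thebibliography}

\end{document}
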